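\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\La}{\Lambda^{-\alpha}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[]{Anomalous dissipation for generalized SQG with a fixed force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove anomalous dissipation of the $L^2$ norm in the vanishing viscosity limit of the generalized surface quasi-geostrophic (SQG) equations on the torus, with a smooth initial datum and an external force that are both independent of the viscosity. The force is arbitrarily small in $L^1_tL^2_x$ and does no work in the limit, yet all of the initial energy is dissipated. This holds for SQG and for every other member of the family except its two endpoints, where it is false. The proof combines an explicit inviscid cascade with a method for steering a viscous and an inviscid solution by the same force.
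\end{abstract}

\maketitle

\section{Introduction}

Let $\Tt^2=(\Rr/2\pi\Zz)^2$, with Lebesgue measure normalized to have mass one, and let $\Lambda=(-\Delta)^{1/2}$. We study the forced active scalar equations
\begin{equation}\label{gSQG}
\pa_t\theta+u\cdot\na\theta=f,\qquad u=\na^\perp\La\theta,\qquad \alpha\in[0,2],
\end{equation}
for scalars of zero mean, together with their viscous approximations
\begin{equation}\label{visc}
\pa_t\theta^\nu+u^\nu\cdot\na\theta^\nu-\nu\Delta\theta^\nu=f,\qquad u^\nu=\na^\perp\La\theta^\nu,\qquad \theta^\nu(0)=\theta_0 .
\end{equation}
Smooth solutions of \eqref{visc} satisfy the energy identity
\begin{equation}\label{energy}
\frac12\|\theta^\nu(t)\|_{L^2}^2+\nu\int_0^t\|\na\theta^\nu\|_{L^2}^2\,ds=\frac12\|\theta_0\|_{L^2}^2+\int_0^t\!\!\int_{\Tt^2}f\theta^\nu\,dx\,ds .
\end{equation}
One speaks of anomalous dissipation when the second term on the left does not tend to zero with $\nu$.

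For $\alpha=1$, \eqref{gSQG} is the SQG equation \cite{CMT,Held}, and the $L^2$ norm measures the surface kinetic energy. For $\alpha=2$ it is the Euler equation for the vorticity, and for $\alpha=0$ the nonlinearity vanishes. Global $L^2$ weak solutions were constructed by Resnick \cite{Res} for SQG and in \cite{CCCGW} for the more singular range $\alpha\in(0,1)$. The corresponding results in bounded domains are due to Constantin and Nguyen \cite{CN} and to Nguyen \cite{Ng}. The solutions in \cite{Ng} are limits of \eqref{visc} with $f=0$. They conserve the Hamiltonian $\|\theta\|_{H^{-\alpha/2}}^2$, but for the energy only an inequality is obtained. The two quantities are expected to behave differently. Compactness rules out anomalous dissipation of the Hamiltonian \cite{DLP,DY}. On the other hand, anomalous dissipation of the energy is the zeroth law of SQG turbulence. It is supported by simulations \cite{VTB}, and a form of it is the hypothesis behind the flux laws of \cite{LLW}. It is absent from long time averages when a critical damping is kept in the equation \cite{CTV}. The nonconservative solutions of SQG in \cite{BSV,IM,DGR,IL,BJN} are built in classes below $L^2$, and not as limits of \eqref{visc}. For active scalars with rough transport noise, see \cite{GLP}.

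For the three-dimensional Navier--Stokes equations, anomalous dissipation was obtained in \cite{BD,BCCDS,Che} with forces that change with the viscosity. Bru\`e and De Lellis asked whether a single force suffices \cite[Question 2.1]{BD}, and they identified $L^1_tL^2_x$ as the natural space of forces for the energy class. These constructions rest on a velocity component that is a passive scalar. Equation \eqref{gSQG} has no such component: the scalar that carries the energy to small scales also generates the flow at those scales.

We answer the question with a single force for \eqref{visc}.

\begin{theo}\label{main}
Let $\alpha\in(0,2)$ and $\eps>0$. There exist an initial datum $\theta_0=\cos(2^{n_0}x_2)$, a force $f\in C^\infty(\Tt^2\times[0,1))$ of zero spatial mean, and a sequence $\nu_j\to0$ with the following properties.
\begin{enumerate}
\item[(i)] $\|f\|_{L^1(0,1;L^2)}\le\eps$, and for every $p\in(1,\infty)$ there is $\sigma>0$ such that $f\in L^{1+\sigma}(0,1;W^{\sigma,p})$.
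\item[(ii)] The unique smooth solutions $\theta^\nu$ of \eqref{visc} on $[0,1)$ satisfy
\begin{equation}\label{nowork}
\lim_{\nu\to0}\int_0^1\!\!\int_{\Tt^2}f\theta^\nu\,dx\,dt=0
\end{equation}
and
\begin{equation}\label{anomaly}
\lim_{j\to\infty}\nu_j\int_0^1\|\na\theta^{\nu_j}\|_{L^2}^2\,dt=\frac12\|\theta_0\|_{L^2}^2 .
\end{equation}
\item[(iii)] As $\nu\to0$, $\theta^\nu$ converges in $C([0,T];H^s)$, for all $T<1$ and all $s$, to a smooth solution $\theta$ of \eqref{gSQG} on $[0,1)$. Moreover,
\[
\lim_{t\uparrow1}\|\theta(t)\|_{L^2}=\|\theta_0\|_{L^2},\qquad \lim_{t\uparrow1}\|\theta(t)\|_{H^{-\alpha/2}}=0 .
\]
\end{enumerate}
The $\nu_j$ can be chosen from any prescribed sequence of positive numbers tending to zero.
\end{theo}

By (iii), extending $\theta$ and $f$ by zero for $t\ge1$ gives a global weak solution in $L^\infty_tL^2_x$. It satisfies the balance of the Hamiltonian at all times, and its energy inequality is strict for $t\ge1$.

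The range of $\alpha$ is optimal. Indeed, let $\alpha=0$ or $\alpha=2$, $\theta_0\in L^2$ and $f\in L^1_tL^2_x$. Along subsequences, $\theta^\nu(t)$ converges weakly for every $t$ to a solution of \eqref{gSQG}. This solution satisfies the inviscid energy identity, trivially if $\alpha=0$, and by the DiPerna--Lions theory \cite{DL} if $\alpha=2$ (see also \cite{NSW}). Lower semicontinuity in \eqref{energy} then shows that the dissipation tends to zero. In particular, forces as in (i) cannot produce the anomaly without the nonlinear term.

The proof has two parts. We first build an inviscid cascade in which a plane wave doubles its frequency under two sawtooth shears, at a small cost in force. Alternating shears are familiar from the passive scalar problem \cite{DEIJ,EL}. Here they are much weaker than the wave, and we have to account for the velocity of the wave itself.

A cascade of this kind is not enough when the force is fixed. Each doubling takes more turnover times than the previous one, so stability estimates lose more than any power of the frequency. They cannot keep a viscous solution near the cascade until it reaches the dissipative scale. Adding a viscous correction to the force does not help either, since the same force acts on the solutions with smaller viscosity and may throw them off.

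The second part, Theorem \ref{shadow}, removes this obstacle. We add to the inviscid solution short pulses of small waves at frequencies far beyond the dissipative scale. The force that sustains these waves has a low frequency part, which balances their mean stress. In the viscous equation the waves are damped, so this part of the force is unopposed. We thus have a control that moves the viscous solution and leaves the inviscid one in place. It reduces the difference of the two solutions to an error that can be removed exactly by solving an elliptic equation.

Some of the ingredients come from earlier work. Acting on low modes through the interaction of high modes is the idea of Agrachev and Sarychev \cite{AS}. The double divergence form of the mean stress is used in convex integration for SQG \cite{BSV,IM}. Waves are used in \cite{BHP} to give two inviscid solutions the same force, and the gluing of exact solutions in time goes back to Isett \cite{Is}.

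Section \ref{sec:pre} contains the basic estimates and the statement of Theorem \ref{shadow}. Theorem \ref{main} is proved in Section \ref{sec:main}, and Theorem \ref{shadow} in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{The viscous problem}
From now on $\alpha\in(0,2)$, $\bar\alpha=\min(\alpha,1)$ and $0<\nu\le1$. Constants may depend on $\alpha$. Unless stated otherwise, scalars are real and have zero spatial mean, and $\|z\|_{H^s}=\|\Lambda^sz\|_{L^2}$. The operator $\La$ is defined to vanish on constants. With $\{g,z\}=\na^\perp g\cdot\na z=\pa_1g\,\pa_2z-\pa_2g\,\pa_1z$, we set
\[
Q(g)=\{\La g,g\},\qquad B(g,z)=\{\La g,z\}+\{\La z,g\},\qquad \cE(g)=\pa_tg+Q(g).
\]
Thus $Q(g+z)=Q(g)+B(g,z)+Q(z)$, and any smooth $g$ solves \eqref{gSQG} with force $\cE(g)$. Since $H^s$ is an algebra for $s\ge2$,
\begin{equation}\label{product}
\|B(g,z)\|_{H^s}\le C_s\|g\|_{H^{s+1}}\|z\|_{H^{s+1}},\qquad s\ge2 .
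\end{equation}

We call $v$ a \emph{viscous solution with force $f$} if $\cE(v)-\nu\Delta v=f$. For smooth data and force, such a solution exists, is unique, and stays smooth as long as the force does. We recall why. The maximum principle bounds $\|v\|_{L^\infty}$, and $\|v\,\na^\perp\La v\|_{L^p}\le C\|v\|_{L^\infty}\|v\|_{W^{1-\bar\alpha,p}}$. The operator $e^{\nu t\Delta}\operatorname{div}$ maps $L^p$ to $W^{1-\bar\alpha,p}$ with norm at most $C_\nu t^{-1+\bar\alpha/2}$, which is locally integrable. Gronwall's lemma therefore bounds $v$ in $W^{1-\bar\alpha,p}$ for every $p\in(1,\infty)$, and the usual parabolic bootstrap applies.

The equations commute with rotations by $\pi/2$. If $\mu$ is a positive integer and $g^\mu(x,t)=g(\mu x,\mu^{2-\alpha}t)$, then
\begin{equation}\label{scaling}
\cE(g^\mu)-\nu\Delta g^\mu=\mu^{2-\alpha}\big(\cE(g)-\nu\mu^\alpha\Delta g\big)^\mu .
\end{equation}
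This scaling preserves the $L^1_tL^p_x$ norm of the force.

\subsection{Energy estimates}
The first inequality below is a form of the commutator estimate of \cite{CCCGW}.

\begin{lemm}\label{comm}
For each $s\in\Rr$ there are $r=r(s)$ and $C=C(s)$ such that, for smooth $g$ and $z$,
\begin{equation}\label{comm1}
|\langle B(g,z),z\rangle_{H^s}|\le C\|g\|_{C^r}\|z\|_{H^s}^2 .
\end{equation}
If $s\ge2$ and $\|z\|_{H^s}\le\nu^{1-\bar\alpha/2}$, then also
\begin{equation}\label{comm2}
|\langle Q(z),z\rangle_{H^s}|\le\frac\nu2\|z\|_{H^{s+1}}^2+C\|z\|_{H^s}^2 .
\end{equation}
\end{lemm}

\begin{proof}
Write $l=k-k'$. The inner product in \eqref{comm1} is the sum over nonzero $k,k',l$ of
\[
-(l^\perp\cdot k)\,|k|^{2s}\big(|l|^{-\alpha}-|k'|^{-\alpha}\big)\,\hat g(l)\hat z(k')\overline{\hat z(k)} .
\]
It is real, so we may symmetrize the multiplier in $k$ and $k'$. The multiplier becomes
\[
-\tfrac12(l^\perp\cdot k)\Big[|l|^{-\alpha}\big(|k|^{2s}-|k'|^{2s}\big)-(|k||k'|)^{-\alpha}\big(|k|^{2s+\alpha}-|k'|^{2s+\alpha}\big)\Big].
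\]
The ratios $|k|/|k'|$ and $|k'|/|k|$ are at most $2|l|$, and $\big||k|-|k'|\big|\le|l|$. By the mean value theorem the multiplier is bounded by $C|l|^{C}|k|^s|k'|^s$, and \eqref{comm1} follows.

Next, $Q(z)=\operatorname{div}(z\na^\perp\La z)$, so that
\[
|\langle Q(z),z\rangle_{H^s}|\le C\|z\|_{H^s}\|z\|_{H^{s+1-\bar\alpha}}\|z\|_{H^{s+1}}\le C\nu^{1-\bar\alpha/2}\|z\|_{H^s}^{\bar\alpha}\|z\|_{H^{s+1}}^{2-\bar\alpha}.
\]
Young's inequality gives \eqref{comm2}.
\end{proof}

\begin{lemm}\label{stab}
Let $s\ge2$, and let $g,z,F$ be smooth on $\Tt^2\times[t_0,t_1]$ with
\[
\pa_tz+B(g,z)+Q(z)-\nu\Delta z=F .
\]
With $r$ as in Lemma \ref{comm} and a suitable $C=C(s)$, put
\[
K=\big(\|z(t_0)\|_{H^s}+\|F\|_{L^1(t_0,t_1;H^s)}\big)\exp\Big(C\int_{t_0}^{t_1}(1+\|g(t)\|_{C^r})\,dt\Big).
\]
If $K<\nu^{1-\bar\alpha/2}$, then $\|z(t)\|_{H^s}\le K$ on $[t_0,t_1]$.
\end{lemm}

\begin{proof}
While $\|z\|_{H^s}\le\nu^{1-\bar\alpha/2}$, Lemma \ref{comm} gives $\frac{d}{dt}\|z\|_{H^s}\le C(1+\|g\|_{C^r})\|z\|_{H^s}+\|F\|_{H^s}$. We conclude by Gronwall's lemma and continuity.
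\end{proof}

\subsection{Oscillations and simultaneous steering}
We shall use the first two terms of the classical expansion of a pseudodifferential operator acting on an oscillating function (\cite{Hor}, \cite[Chapter VIII]{Tay}), applied to the symbol $|\xi|^{-\alpha}$.

\begin{lemm}\label{wkb}
Let $k\in\Zz^2\setminus\{0\}$ and $\phi(x)=k\cdot x+\varphi(x)$, where $\varphi\in C^\infty(\Tt^2;\Rr)$ and $|\na\varphi|\le1/2$. For $b\in C^\infty(\Tt^2;\mathbb C)$ and $n\in\Zz\setminus\{0\}$,
\[
e^{-in\phi}\La(be^{in\phi})=|n|^{-\alpha}\Big(|\na\phi|^{-\alpha}b+\frac in\big(\alpha|\na\phi|^{-\alpha-2}\na\phi\cdot\na b+c_\phi b\big)+\frac1{n^2}R_nb\Big),
\]
where $c_\phi=-\frac12\na^2_\xi|\xi|^{-\alpha}\big|_{\xi=\na\phi}:\na^2\varphi$. For each $r$ there is $r'$ such that $\|R_nb\|_{C^r}\le C\|b\|_{C^{r'}}$, with $C$ depending only on $r$, $k$ and a bound for $\|\varphi\|_{C^{r'}}$. If $b$ and $\varphi$ depend smoothly on a parameter, the same holds with derivatives in the parameter included in all three norms.
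\end{lemm}

The next theorem is the main tool. It says that a smooth inviscid trajectory can be modified slightly, and only in the interior of its time interval, so that the viscous solution with the same force forgets its past exactly. The length of the interval may be a power of $1/\nu$, and no stability is assumed.

\begin{theo}\label{shadow}
There exist $\kappa,\gamma_0,\nu_*\in(0,1)$ and an integer $r_0\ge1$, depending only on $\alpha$, with the following property. Let $0<\nu\le\nu_*$ and $\nu^{\gamma_0}\le S\le\nu^{-\gamma_0}$. Let $g\in C^\infty(\Tt^2\times[0,S])$ and $v_0\in C^\infty(\Tt^2)$ satisfy
\[
\|g\|_{C^{r_0}(\Tt^2\times[0,S])}\le\nu^{-\gamma_0},\qquad \|v_0-g(0)\|_{C^{r_0}}\le\nu^{1-\gamma_0}.
\]
Then there are $h\in(0,\min(S,1)]$ and $m\in C^\infty(\Tt^2\times[0,S])$, equal to $g$ near $t=0$ and near $t=S$, such that:
\begin{enumerate}
\item[(a)] $\|\cE(m)-\cE(g)\|_{L^1_tL^\infty_x}\le\nu^{\kappa/2}$ and $\|\cE(m)-\cE(g)\|_{L^\infty_tC^1_x}\le\nu^{-2}$.
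\item[(b)] The viscous solution $v$ with force $\cE(m)$ and $v(0)=v_0$ satisfies $v(S)=\bar v(S)$, where $\bar v$ is the viscous solution on $[S-h,S]$ with force $\cE(g)$ and $\bar v(S-h)=g(S-h)$.
\end{enumerate}
\end{theo}

In particular, if $g(x,t)=\cos(\xi\cdot x)$ for $t\in[S-h,S]$, then $\cE(g)=0$ there, and (b) reads
\begin{equation}\label{exact}
v(S)=e^{-\nu|\xi|^2h}\cos(\xi\cdot x).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{An inviscid cascade}
We begin by changing one component of the wave vector of a plane wave.

\begin{lemm}\label{shear}
Let $\lambda$ be a sufficiently large integer. Let $\xi^0=(\xi_1^0,\xi_2)$ and $\xi^1=(\xi^1_1,\xi_2)$ be points of $\Zz^2$ with $\lambda\le|\xi_2|\le2\lambda$ and $|\xi_1^0|,|\xi_1^1|\le2\lambda$. There is a smooth function $g$ on $\Tt^2\times[0,\lambda^{\alpha/2}+2]$, equal to $\cos(\xi^0\cdot x)$ near the initial time and to $\cos(\xi^1\cdot x)$ near the final time, such that
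\begin{equation}\label{cascade:est}
\|g\|_{C^r_{x,t}}\le C_r\lambda^r\quad(r\ge0),\qquad \|\cE(g)\|_{L^1_tL^p_x}\le C\lambda^{-\alpha/(8p)}\quad(1\le p<\infty).
\end{equation}
\end{lemm}

\begin{proof}
Put $\rho=\lambda^{-\alpha/8}$ and $\tau=\lambda^{\alpha/2}=\rho^{-4}$. Fix an even mollifier of scale $\rho$ supported in $[-\rho,\rho]$. Let $\chi$ be the mollification of the indicator function of $[-\pi+2\rho,\pi-2\rho]$. Let $Z$ be the mollification of the periodic extension of $x_1^2/2$, $|x_1|\le\pi$. Then $Z'(x_1)=x_1$ on the support of $\chi$, and for every $M$,
\begin{equation}\label{fourier}
|\hat\chi(\omega)|\le C_M(1+\rho|\omega|)^{-M}\quad(\omega\in\Rr),\qquad |\hat Z(k)|\le C_M|k|^{-2}(1+\rho|k|)^{-M}\quad(k\in\Zz\setminus\{0\}).
\end{equation}
Let $\zeta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$.

1. \emph{Self-interaction of a truncated wave.} For $\xi=(\xi_1,\xi_2)$ with $\xi_1$ real, let $b=\chi(x_1)\cos(\xi\cdot x)$ for $|x_1|\le\pi$, extended periodically. This function is smooth and has zero mean. We have
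\[
b=\operatorname{Re}\sum_{k\in\Zz}c_ke^{i(kx_1+\xi_2x_2)},\qquad \sum_k|k-\xi_1|^j|c_k|\le C_j\rho^{-j-1},
\]
by \eqref{fourier}. Set $R=\La b-|\xi|^{-\alpha}b$ and $X=\pa_1-(\xi_1/\xi_2)\pa_2$. On the $k$th mode, $X$ acts as multiplication by $i(k-\xi_1)$. The derivative of $k\mapsto(k^2+\xi_2^2)^{-\alpha/2}$ is bounded by $C\lambda^{-\alpha-1}$. Hence, pointwise,
\begin{equation}\label{Rbounds}
|\pa_2R|\le C\lambda^{-\alpha}\rho^{-2},\quad |XR|\le C\lambda^{-\alpha-1}\rho^{-3},\quad |\pa_2b|\le C\lambda,\quad |Xb|\le C\rho^{-1}.
\end{equation}
It follows that
\begin{equation}\label{self}
|Q(b)|=|\{R,b\}|=|XR\,\pa_2b-\pa_2R\,Xb|\le C\lambda^{-\alpha}\rho^{-3}=C\rho^5 .
\end{equation}

2. \emph{Removing and restoring thin strips.} During the first unit of time we take
\[
g=(1-\zeta(t))\cos(\xi^0\cdot x)+\zeta(t)\chi(x_1)\cos(\xi^0\cdot x).
\]
The bounds \eqref{Rbounds} and \eqref{self} hold for $g$ in place of $b$, and $\|\pa_tg\|_{L^p}\le C\rho^{1/p}$. So this step costs $C\rho^{1/p}$ in $L^1_tL^p_x$. During the last unit of time we reverse the procedure, with $\xi^1$ in place of $\xi^0$. This is possible because $\xi^1$ has integer components.

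3. \emph{Shearing.} We parametrize the remaining interval by $t\in[0,\tau]$. Let $b$ be the function of step 1 with $\xi_1(t)=\xi_1^0+(\xi_1^1-\xi_1^0)\zeta(t/\tau)$, and let $\Psi=-(\xi_1'(t)/\xi_2)Z(x_1)$. Then
\[
\pa_tb+\{\Psi,b\}=0 .
\]
Let $P$ be the projection onto the frequencies $0<|k|\le\lambda/2$ in $x_1$. Define $\Theta(x_1,t)$, with spectrum in this set, by
\[
\hat\Theta(k,t)=\frac{\hat\Psi(k,t)}{|k|^{-\alpha}-|\xi(t)|^{-\alpha}},\qquad\text{so that}\qquad \La\Theta-|\xi|^{-\alpha}\Theta=P\Psi .
\]
The term $|\xi|^{-\alpha}\Theta$ compensates for the transport of $\Theta$ by the velocity of $b$. Since $|k|\le|\xi|/2$ and $\alpha<2$, \eqref{fourier} gives
\[
|\pa_t^i\pa_1^j\Theta|\le C_{i,j}\tau^{-1-i}\rho^{-1-j},\qquad |\pa_1(P\Psi-\Psi)|\le C_M\tau^{-1}(\rho\lambda)^{-M}.
\]
Also, $\Theta=0$ near $t=0$ and $t=\tau$. We take $g=b+\Theta$. Then $\La g=|\xi|^{-\alpha}g+R+P\Psi$, and therefore
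\[
\cE(g)=\pa_t\Theta+\{R,b\}-\pa_2R\,\pa_1\Theta+\pa_1(P\Psi-\Psi)\,\pa_2b .
\]
By \eqref{Rbounds} and \eqref{self}, with $M$ large,
\[
\tau\|\cE(g)\|_{L^\infty}\le C\big(\tau^{-1}\rho^{-1}+\tau\rho^5+\lambda^{-\alpha}\rho^{-4}+\lambda(\rho\lambda)^{-M}\big)\le C\rho .
\]
This proves the second bound in \eqref{cascade:est}. The first follows from the formulas for $b$ and $\Theta$.
\end{proof}

\begin{prop}\label{double}
For every sufficiently large integer $\lambda$ there are $S\in[1,3\lambda]$ and $g\in C^\infty(\Tt^2\times[0,S])$ satisfying \eqref{cascade:est}, with $g=\cos(\lambda x_2)$ near $t=0$ and $g=\cos(2\lambda x_1)$ on $[S-1,S]$. The same is true with $x_1$ and $x_2$ exchanged.
\end{prop}

\begin{proof}
Use Lemma \ref{shear} to go from $(0,\lambda)$ to $(2\lambda,\lambda)$, and its rotation by $\pi/2$ to go from $(2\lambda,\lambda)$ to $(2\lambda,0)$. Then keep $g$ constant for one unit of time. A rotation gives the last assertion.
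\end{proof}

\subsection{Construction of the force}
With the constants of Theorem \ref{shadow}, fix $\gamma>0$ such that
\begin{equation}\label{gamma}
\gamma(r_0+2)<\gamma_0(1-\alpha/2).
\end{equation}
Define the nondecreasing sequences of integers
\[
\lambda_n=2^{\lfloor\gamma n\rfloor},\qquad \mu_n=2^n/\lambda_n .
\]
Let $\Phi_n=\cos(2^nx_2)$ for even $n$ and $\Phi_n=\cos(2^nx_1)$ for odd $n$. For large $n$, let $g_n$ and $S_n$ be given by Proposition \ref{double} with $\lambda=\lambda_n$, oriented so that $g_n^{\mu_n}$ leads from $\Phi_n$ to $\Phi_{n+1}$. We call this trajectory the $n$th stage. Its duration is
\[
T_n=\mu_n^{\alpha-2}S_n\le3\cdot2^{-(2-\alpha-3\gamma)n},
\]
which is summable by \eqref{gamma}. By \eqref{scaling} and \eqref{cascade:est}, its force $f_n=\cE(g_n^{\mu_n})$ satisfies
\begin{equation}\label{fn}
\|f_n\|_{L^1_tL^p_x}\le C2^{-\gamma\alpha n/(8p)},\qquad \|f_n\|_{L^\infty_tC^1_x}\le C2^{Cn}.
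\end{equation}

Let $t_j=1-2^{-j}$. We construct $\theta$ on the intervals $[t_j,t_{j+1}]$ one after another, and we set $f=\cE(\theta)$. We start with $\theta_0=\Phi_{n_0}$, where $n_0$ is a large even integer. The induction hypothesis is that $\theta$ is smooth on $[0,t_j]$, that $\theta=\Phi_{n_j}$ near $t_j$, and that
\begin{equation}\label{room}
\sum_{n\ge n_j}T_n\le2^{-j-3}.
\end{equation}

Let $\nu$ be a small number, and let $n_*$ be the integer with
\begin{equation}\label{nstar}
4^j\le\nu4^{n_*}<4^{j+1}.
\end{equation}
Then $n_*\to\infty$ as $\nu\to0$. In the three steps below, $C_j$ denotes constants that depend on the construction on $[0,t_j]$ but not on $\nu$, and $\nu$ is taken small enough in terms of them.

1. \emph{Resetting the viscous solution.} On $[0,t_j]$, the difference $\theta^\nu-\theta$ solves the equation of Lemma \ref{stab} with $g=\theta$ and $F=\nu\Delta\theta$. Hence $\|\theta^\nu(t_j)-\Phi_{n_j}\|_{C^{r_0}}\le C_j\nu$. We apply Theorem \ref{shadow} with $S=2^{-j-3}$, $g\equiv\Phi_{n_j}$ and $v_0=\theta^\nu(t_j)$, and we continue $\theta$ by the resulting function $m$. By \eqref{exact}, at the end of this interval
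\[
\theta=\Phi_{n_j},\qquad \theta^\nu=c_{n_j}\Phi_{n_j},\qquad 0\le1-c_{n_j}\le\nu4^{n_j}.
\]

2. \emph{Running the cascade.} For $n_j\le n\le n_*$ set $\tilde\nu_n=\nu\mu_n^\alpha$. By \eqref{nstar},
\begin{equation}\label{nutilde}
4^{-n_*}\le\nu\le\tilde\nu_n\le4^{j+1}2^{-(2-\alpha)n_*}\le2^{-(1-\alpha/2)n_*}.
\end{equation}
Suppose that $n<n_*$ and that we have reached a time at which
\begin{equation}\label{state}
\theta=\Phi_n,\qquad \theta^\nu=c_n\Phi_n,\qquad 0\le1-c_n\le C_j\tilde\nu_n\lambda_n^2 .
\end{equation}
Step 1 gives this for $n=n_j$, and we may assume $C_j\ge4$. Both functions in \eqref{state} are $2\pi/\mu_n$-periodic. After the scaling \eqref{scaling}, the viscosity is $\tilde\nu_n$ and the viscous datum is $c_ng_n(0)$. By \eqref{cascade:est}, the three quantities
\[
S_n,\qquad \|g_n\|_{C^{r_0}},\qquad \tilde\nu_n^{-1}\|c_ng_n(0)-g_n(0)\|_{C^{r_0}}
\]
are at most $CC_j2^{\gamma(r_0+2)n_*}$. By \eqref{gamma} and \eqref{nutilde}, this is less than $\tilde\nu_n^{-\gamma_0}$ when $\nu$ is small, uniformly in $n$. So Theorem \ref{shadow} applies to $g_n$ with viscosity $\tilde\nu_n$. We continue $\theta$ by the rescaling $m^{\mu_n}$ of the resulting function. By uniqueness for the viscous problem and by \eqref{exact}, at the end of the stage $\theta=\Phi_{n+1}$ and $\theta^\nu=c_{n+1}\Phi_{n+1}$, where
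\[
0\le1-c_{n+1}\le4\tilde\nu_n\lambda_n^2\le4\tilde\nu_{n+1}\lambda_{n+1}^2,\qquad c_{n+1}>0 .
\]
Thus \eqref{state} holds for $n+1$ with the same constant. We proceed in this way until $n=n_*$.

3. \emph{Waiting.} By \eqref{room}, at least $2^{-j-2}$ units of time remain before $t_{j+1}$. During this time we keep $\theta=\Phi_{n_*}$, so that $f=0$. The viscous solution is a multiple of $\Phi_{n_*}$ and decays as under the heat equation. By \eqref{nstar},
\begin{equation}\label{decay}
\|\theta^\nu(t_{j+1})\|_{L^2}\le\exp(-\nu4^{n_*}2^{-j-2})\le\exp(-2^{j-2}).
\end{equation}

We now fix $\nu=\nu_j\le2^{-j}$ so small that the above applies, that $n_{j+1}:=n_*$ exceeds $n_j$, and that \eqref{room} holds for $j+1$. Any sufficiently small value will do, so $\nu_j$ can be taken from a prescribed sequence. The pieces of $\theta$ join smoothly, since each is constant in time near its endpoints. This completes the induction.

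On $[t_j,t_{j+1}]$, the force is the sum of time translates of $f_n$, $n_j\le n<n_{j+1}$, and of a correction $F_j$. The correction consists of at most $n_{j+1}+1$ pieces with disjoint time supports. By Theorem \ref{shadow}(a), \eqref{scaling} and \eqref{nutilde},
\begin{equation}\label{Fj}
\|F_j\|_{L^1_tL^\infty_x}\le(n_{j+1}+1)2^{-(1-\alpha/2)\kappa n_{j+1}/2},\qquad \|F_j\|_{L^\infty_tC^1_x}\le2^{7n_{j+1}}.
\end{equation}
The $n_j$ are strictly increasing, so \eqref{fn} and \eqref{Fj} give $\|f\|_{L^1(0,1;L^2)}\le\eps$ if $n_0$ is large. For $\sigma\in(0,1)$ we also have the interpolation inequality
\[
\|F\|_{L^{1/(1-\sigma)}_tW^{\sigma,p}_x}\le C\|F\|_{L^1_tL^p_x}^{1-\sigma}\|F\|_{L^\infty_tC^1_x}^\sigma .
\]
For $\sigma=\sigma(p)$ small, the resulting bounds for $f_n$ and $F_j$ are summable. This proves (i).

\subsection{Vanishing viscosity}
For $T<1$, the function $\theta$ is smooth on $\Tt^2\times[0,T]$. Lemma \ref{stab} shows that $\|\theta^\nu-\theta\|_{C([0,T];H^s)}=O(\nu)$ for every $s$. Put
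\[
\eps_j=\|f\|_{L^1(t_j,1;L^2)},
\]
which tends to zero. Testing \eqref{gSQG} with $\theta$ and with $\La\theta$, we find for $t\in[t_j,1)$ that
\[
\big|\|\theta(t)\|_{L^2}-\|\Phi_{n_j}\|_{L^2}\big|\le\eps_j,\qquad \|\theta(t)\|_{H^{-\alpha/2}}\le\|\Phi_{n_j}\|_{H^{-\alpha/2}}+\eps_j .
\]
Since $\|\Phi_n\|_{L^2}=\|\theta_0\|_{L^2}$ and $\|\Phi_n\|_{H^{-\alpha/2}}\to0$, this proves (iii).

For fixed $j$,
\[
\lim_{\nu\to0}\int_0^{t_j}\!\!\int_{\Tt^2}f\theta^\nu\,dx\,dt=\int_0^{t_j}\!\!\int_{\Tt^2}f\theta\,dx\,dt=\frac12\|\Phi_{n_j}\|_{L^2}^2-\frac12\|\theta_0\|_{L^2}^2=0 .
\]
Since $\|\theta^\nu(t)\|_{L^2}\le\|\theta_0\|_{L^2}+\eps$, the work done on $[t_j,1)$ is at most $(\|\theta_0\|_{L^2}+\eps)\eps_j$ in absolute value, for every $\nu$. Letting $j\to\infty$, we obtain \eqref{nowork}.

Finally, by \eqref{decay},
\[
\sup_{t_{j+1}\le t<1}\|\theta^{\nu_j}(t)\|_{L^2}\le\exp(-2^{j-2})+\eps_{j+1}\longrightarrow0 .
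\]
We let $t\uparrow1$ in \eqref{energy} with $\nu=\nu_j$, and then let $j\to\infty$. Together with \eqref{nowork}, this gives \eqref{anomaly}. \qed

\begin{rema}
The induction can start at $j=1$ after an arbitrary smooth history on $[0,1/2]$ ending at some $\Phi_{n_1}$ with $n_1$ large. Hence every smooth datum of zero mean exhibits anomalous dissipation under some fixed force with the regularity stated in (i). That force need not be small, and it may do work on $[0,1/2]$.
\end{rema}

\begin{rema}
The method has three limitations. It needs a force, and the force is unbounded near $t=1$. It steers one viscosity at a time, so \eqref{anomaly} is obtained along a sequence. It also uses exact periodicity at each stage. We do not settle the unforced problem, the full limit $\nu\to0$ in \eqref{anomaly}, or the case of bounded domains.
\end{rema}

\section*{Appendix: Proof of Theorem \ref{shadow}}
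\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\theHequation}{A.\arabic{equation}}

\subsection*{Parameters and reduction to one time step}
For a small $\kappa>0$, set
\[
\delta=\nu^{3\kappa},\qquad N=\big\lceil\nu^{-\min(1,1/\alpha)+7\kappa}\big\rceil,\qquad A=\Big(\frac{\nu N^\alpha}{\delta}\Big)^{1/2},\qquad \eta=\frac1{\nu N^2},\qquad E=\nu^{-\kappa}\eta .
\]
A pulse will have duration $\delta$, frequency $N$ and amplitude $A$, and $E$ will bound the oscillating response of the viscous solution. From the definitions,
\begin{equation}\label{par1}
\nu N\le C\nu^{7\kappa},\qquad A\le C\nu^{2\kappa}.
\end{equation}
We fix $\kappa=\kappa(\alpha)$ so small that, for small $\nu$,
\begin{equation}\label{par2}
N^{-1}+\eta(\delta^{-1}+N^{1-\alpha})\le\delta,\qquad E\le1,\qquad N^{-\alpha}E^2\le\nu,
\end{equation}
\begin{equation}\label{par3}
E\le\nu^{1-\alpha/2+\kappa}\quad\text{if }\alpha\le1,\qquad N^{1-\alpha}E\le\nu^{1/2+\kappa}\quad\text{if }\alpha>1 .
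\end{equation}
This is possible because at $\kappa=0$ each inequality holds with a positive power of $\nu$ to spare. Indeed, at $\kappa=0$ and up to constants, we have $N=\nu^{-1}$ and $\eta=E=\nu$ if $\alpha\le1$. If $\alpha>1$, we have $N=\nu^{-1/\alpha}$, $\eta=E=\nu^{2/\alpha-1}$ and $N^{1-\alpha}E=\nu^{1/\alpha}$.

If the theorem were false with this $\kappa$, then for every integer $q\ge2$ there would be data $(\nu,S,g,v_0)$ satisfying the hypotheses with $\gamma_0=\nu_*=1/q$ and $r_0=q$, but not the conclusion. It therefore suffices to consider a sequence of data satisfying these hypotheses, and to prove the conclusion for large $q$.

Divide $[0,S]$ into steps of equal length $h\in[\nu^\kappa,2\nu^\kappa]$. For a function $b$ and a positive number $X$, both depending on $q$, we write $b\prec X$ or $b=O_\prec(X)$ if, for every $r$ and every $\eps>0$,
\[
\max_{i+j\le r}\|(\delta\pa_t)^i\na^jb\|_{L^\infty}\le\nu^{-\eps}X
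\]
for all large $q$, uniformly over the steps. The notation also applies to numbers and to functions independent of time. It is compatible with sums, products, spatial derivatives and $\La$. The operator $\pa_t$ costs a factor $\delta^{-1}$, and integration over a time interval of length $O(\delta)$ gains a factor $\delta$. The hypotheses give
\[
S\prec1,\qquad g\prec1,\qquad v_0-g(0)\prec\nu .
\]

Consider one step, which we translate to $[0,h]$. If $v$ is a viscous solution with force $\cE(g)$, then $w=v-g$ solves
\begin{equation}\label{free}
\pa_tw+B(g,w)+Q(w)-\nu\Delta w=\nu\Delta g .
\end{equation}
Let $\bar w$ be the solution of \eqref{free} with $\bar w(0)=0$. Since $h\|g\|_{C^r}\to0$ for every $r$, Lemma \ref{stab} gives
\begin{equation}\label{wbar}
\|\bar w(t)\|_{H^s}\prec\nu t\qquad(0<t\le h,\ s\ge2).
\end{equation}

We shall prove the following statement. \emph{Given $w_0\prec\nu$, there is a smooth $m$, equal to $g$ near $t=0$ and $t=h$, such that
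\begin{equation}\label{stepcost}
\|\cE(m)-\cE(g)\|_{L^1(0,h;L^\infty)}\prec\nu^{2\kappa},\qquad \|\cE(m)-\cE(g)\|_{L^\infty(0,h;C^1)}\prec\nu^{-1},
\end{equation}
and such that the viscous solution with force $\cE(m)$ and $v(0)=g(0)+w_0$ satisfies $v(h)=g(h)+\bar w(h)$.}

The theorem follows from it. On the first step we take $w_0=v_0-g(0)$. On every later step, $w_0$ is the final value of $\bar w$ from the preceding step. These functions do not depend on the modifications already made, and by \eqref{wbar} they are $O_\prec(\nu)$ uniformly. Hence no constants accumulate. There are $O_\prec(\nu^{-\kappa})$ steps, so \eqref{stepcost} gives (a), and the last step gives (b).

We use two pulses on $[0,2\delta]$ and a gluing on $[2\delta,h]$.

\subsection*{Phases and waves}
Let $I_1=[0,\delta]$, $I_2=[\delta,2\delta]$, $k^1=(1,0)$ and $k^2=(1,1)$. On $I_l$ we need a phase $\phi$ with $\phi-k^l\cdot x$ periodic and
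\begin{equation}\label{eikonal}
\phi-k^l\cdot x\prec\delta,\qquad \pa_t\phi+H(\phi)\prec N^{-1},\qquad H(\phi):=\{\La g,\phi\}+N^{-\alpha}|\na\phi|^{-\alpha}\{\phi,g\}.
\end{equation}
Set $\phi_0=k^l\cdot x$ and $\phi_{n+1}=k^l\cdot x-\int H(\phi_n)\,dt$, integrating from the left endpoint of $I_l$. By induction, $\phi_n-k^l\cdot x\prec\delta$ and $\phi_{n+1}-\phi_n\prec\delta^{n+1}$. Therefore
\[
\pa_t\phi_{n+1}+H(\phi_{n+1})=H(\phi_{n+1})-H(\phi_n)\prec\delta^{n+1},
\]
and a fixed number of iterations gives \eqref{eikonal}.

A \emph{wave of size $X$} is a real function on $\Tt^2\times[0,2\delta]$ which on each $I_l$ has the form
\[
\sum_{0<|j|\le J}b_je^{ijN\phi},\qquad b_j\prec X .
\]
Here $J$ does not depend on $q$, and the $b_j$ vanish near the endpoints of $I_l$. A \emph{slow function of size $X$} is a real function $G\prec X$ on $\Tt^2\times[0,2\delta]$. We do not require these functions to have zero mean. This is harmless because $Q$, $B$ and $\Delta$ ignore additive functions of time, and we subtract the means at the end.

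Write $\La(be^{ijN\phi})=(P_jb)e^{ijN\phi}$. Lemma \ref{wkb}, with parameter $t/\delta$, shows that for $b\prec X$,
\begin{equation}\label{Pj}
P_jb=|jN|^{-\alpha}|\na\phi|^{-\alpha}b+O_\prec(N^{-\alpha-1}X).
\end{equation}
Let $U$ and $V$ be waves of sizes $X$ and $Y$, and let $G$ be slow of size $Y$. We have the following rules.
\begin{enumerate}
\item[(W1)] $\pa_tU+B(g,U)$ is a wave of size $(\delta^{-1}+N^{1-\alpha})X$. It has size $\delta^{-1}X$ if $U$ contains only the harmonics $j=\pm1$.
\item[(W2)] $B(G,U)$ is a wave of size $NXY$.
\item[(W3)] $B(U,V)$ is the sum of a wave of size $N^{1-\alpha}XY$ and a slow function of size $N^{-\alpha}XY$.
\item[(W4)] There is a wave $U'$ of size $\eta X$ such that $U-\nu\Delta U'$ is a wave of size $X/N$.
\end{enumerate}

For (W1), the amplitude of $(\pa_t+B(g,\cdot))(be^{ijN\phi})$ is
\[
\pa_tb+\{\La g,b\}+\{P_jb,g\}+ijN\Big[(\pa_t\phi+\{\La g,\phi\})b+\{\phi,g\}P_jb\Big].
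\]
By \eqref{eikonal} and \eqref{Pj}, the square bracket equals $(|j|^{-\alpha}-1)N^{-\alpha}|\na\phi|^{-\alpha}\{\phi,g\}b+O_\prec(X/N)$.

Rule (W2) follows from \eqref{Pj}. For (W3), we use $\{\phi,\phi\}=0$ to write
\begin{equation}\label{bracket}
\{\La(be^{ijN\phi}),b'e^{ij'N\phi}\}=\Big[\{P_jb,b'\}+iN\big(jP_jb\,\{\phi,b'\}-j'b'\{\phi,P_jb\}\big)\Big]e^{i(j+j')N\phi}.
\end{equation}
The amplitude is $O_\prec(N^{1-\alpha}XY)$. When $j'=-j$, the two brackets that make up $B$ add to
\[
\{P_jb,b'\}+\{P_{-j}b',b\}+ijN\{\phi,\,b'P_jb-bP_{-j}b'\}.
\]
This is $O_\prec(N^{-\alpha}XY)$, because the leading terms in \eqref{Pj} cancel.

For (W4), take the amplitudes $b_j'=-b_j/(\nu j^2N^2|\na\phi|^2)$.

\subsection*{The pulses}
Let
\[
D_l=\frac\alpha4|k^l|^{-\alpha-2}\big((k^l)^\perp\cdot\na\big)\big(k^l\cdot\na\big).
\]
The operators $D_1$ and $D_2$ are nonzero multiples of $\pa_1\pa_2$ and $\pa_2^2-\pa_1^2$. So $D_1^2+D_2^2$ is elliptic and is invertible on functions of zero mean. Define
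\[
\rho_l=D_l(D_1^2+D_2^2)^{-1}(w_0/\nu),\qquad a_l=\big(1+\|\rho_l\|_{L^\infty}+\rho_l\big)^{1/2}.
\]
Then $a_l\prec1$ and
\begin{equation}\label{decomp}
\nu\big(D_1a_1^2+D_2a_2^2\big)=w_0 .
\end{equation}
Choose real cutoffs $\zeta_l(t)\prec1$, supported in the interior of $I_l$, with $\int\zeta_l^2\,dt=\delta$. On $I_l$ we set
\[
W=b\cos(N\phi),\qquad b=A\zeta_l(t)a_l(x),
\]
and we take $m=g+W$ on $[0,2\delta]$. The additional force is
\[
F=\cE(g+W)-\cE(g)=\pa_tW+B(g,W)+Q(W).
\]
By (W1), (W3) and \eqref{par1}, $F$ is the sum of a slow function $F_{\rm slow}$ and a wave of size
\[
A\delta^{-1}+N^{1-\alpha}A^2=(A+\nu N)\delta^{-1}\prec\nu^{-\kappa}.
\]
By \eqref{bracket},
\[
F_{\rm slow}=\tfrac12\{\operatorname{Re}P_1b,b\}-\tfrac N2\{\phi,\,b\operatorname{Im}P_1b\}.
\]
Since $\na\phi=k^l+O_\prec(\delta)$ and $N^{-1}\le\delta$, Lemma \ref{wkb} gives
\[
\operatorname{Re}P_1b=N^{-\alpha}\big(|k^l|^{-\alpha}b+O_\prec(A\delta)\big),\qquad
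\operatorname{Im}P_1b=N^{-\alpha-1}\big(\alpha|k^l|^{-\alpha-2}k^l\cdot\na b+O_\prec(A\delta)\big).
\]
As $N^{-\alpha}A^2=\nu/\delta$, we obtain $F_{\rm slow}=-(\nu/\delta)\zeta_l^2D_la_l^2+O_\prec(\nu)$ on $I_l$. Hence, by \eqref{decomp},
\begin{equation}\label{impulse}
F_{\rm slow}\prec\nu/\delta,\qquad \int_0^{2\delta}F_{\rm slow}\,dt=-w_0+O_\prec(\nu\delta).
\end{equation}
Moreover,
\[
\|F\|_{L^1(0,2\delta;L^\infty)}\prec\delta\nu^{-\kappa}=\nu^{2\kappa},\qquad \|F\|_{L^\infty(0,2\delta;C^1)}\prec N\nu^{-\kappa}\prec\nu^{-1},
\]
in agreement with \eqref{stepcost}.

\subsection*{The viscous response}
Let $v$ be the viscous solution with force $\cE(g)+F$ and $v(0)=g(0)+w_0$. We claim that
\begin{equation}\label{response}
\|v(2\delta)-g(2\delta)\|_{H^5}\prec\nu\delta .
\end{equation}
The difference $e=v-g$ solves $\cR(e)=0$, where
\[
\cR(e)=\pa_te+B(g,e)+Q(e)-\nu\Delta e-\nu\Delta g-F .
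\]

1. \emph{Approximate solutions.} For each fixed $n\ge0$ we construct $e_n=G_n+U_n$, where $G_n$ is slow of size $\nu$ with $G_n(0)=w_0$, and $U_n$ is a wave of size $E$. We require that $\cR(e_n)=R_n+R'_n$, with
\begin{equation}\label{residual}
R_n\ \text{slow of size}\ \nu\delta^{n-1},\qquad R_n'\ \text{a wave of size}\ \nu^{-\kappa}\delta^n .
\end{equation}
For $n=0$ we take $G_0\equiv w_0$ and $U_0=0$. Then $R_0=-F_{\rm slow}+O_\prec(\nu)$, and \eqref{residual} holds.

Given $e_n$, let $G'=-\int_0^tR_n\,ds$, and let $U'$ be given by (W4) applied to $R'_n$. Their sizes are $\nu\delta^n$ and $E\delta^n$. Put $G_{n+1}=G_n+G'$ and $U_{n+1}=U_n+U'$. Then
\begin{align*}
\cR(e_{n+1})={}&\big[B(g+G_n,G')+Q(G')-\nu\Delta G'\big]+\big[R_n'-\nu\Delta U'\big]+\big[\pa_tU'+B(g,U')\big]\\
&+\big[B(G_{n+1},U')+B(G',U_n)\big]+\big[B(U_n,U')+Q(U')\big].
\end{align*}
The first group is slow of size $\nu\delta^n$. By (W4), (W1) and (W2), the next three are waves of sizes
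\[
\nu^{-\kappa}\delta^nN^{-1},\qquad \nu^{-\kappa}\delta^n\eta(\delta^{-1}+N^{1-\alpha}),\qquad N\nu E\delta^n=\nu^{-\kappa}\delta^nN^{-1}.
\]
By (W3), the last group is a wave of size $\nu^{-\kappa}\delta^n\eta N^{1-\alpha}E$ plus a slow function of size $N^{-\alpha}E^2\delta^n$. In view of \eqref{par2}, this proves \eqref{residual} for $n+1$.

Waves vanish at $t=0$ and $t=2\delta$, and all slow corrections after the first have size $\nu\delta$. So \eqref{impulse} gives, for $n\ge1$,
\begin{equation}\label{enfinal}
e_n(2\delta)=w_0+\int_0^{2\delta}F_{\rm slow}\,dt+O_\prec(\nu\delta)\prec\nu\delta .
\end{equation}

2. \emph{The remainder in a low norm.} Let $M$ be a large number, to be fixed in terms of $\alpha$ only. Each spatial derivative of a wave costs at most $N\le\nu^{-1}$. By \eqref{residual} we can therefore choose a fixed $n\ge1$ such that $\|\cR(e_n)\|_{H^5}\le\nu^M$ for large $q$. We now subtract the spatial means from $W$, $F$, $G_n$, $U_n$ and $\cR(e_n)$, which preserves all the estimates. The function $z=v-g-e_n$ satisfies
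\[
\pa_tz+B(g+G_n,z)+B(U_n,z)+Q(z)-\nu\Delta z=-\cR(e_n),\qquad z(0)=0 .
\]
Let $s_0=0$ if $\alpha\le1$ and $s_0=-\alpha/2$ if $\alpha>1$. In both cases $\langle Q(z),z\rangle_{H^{s_0}}=0$.

If $\alpha\le1$, integration by parts and \eqref{par3} give
\[
|\langle B(U_n,z),z\rangle_{L^2}|=\Big|\int U_n\{\La z,z\}\,dx\Big|\le\|U_n\|_{L^\infty}\|z\|_{H^{1-\alpha}}\|z\|_{H^1}\le\nu^{1-\alpha/2}\|z\|_{L^2}^\alpha\|z\|_{H^1}^{2-\alpha}.
\]
If $\alpha>1$, then $\|\na\La U_n\|_{L^\infty}\prec N^{1-\alpha}E$, and \eqref{par3} gives
\begin{align*}
|\langle B(U_n,z),z\rangle_{H^{-\alpha/2}}|&=\Big|\int z\{\La U_n,\La z\}\,dx\Big|\\
&\le\nu^{1/2}\|z\|_{L^2}\|z\|_{H^{1-\alpha}}\le\nu^{1/2}\|z\|_{H^{-\alpha/2}}\|z\|_{H^{1-\alpha/2}} .
\end{align*}
In either case the term is at most $\nu\|z\|_{H^{s_0+1}}^2+C\|z\|_{H^{s_0}}^2$. For $B(g+G_n,z)$ we use \eqref{comm1}, noting that $\delta\|g+G_n\|_{C^r}\to0$. Gronwall's lemma yields $\|z\|_{H^{s_0}}\le C\nu^M$ on $[0,2\delta]$.

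3. \emph{The remainder in $H^5$.} Let $r=r(5)$ be as in Lemma \ref{comm}, and assume as we may that $r\ge1$. For large $q$ we have $\|g+e_n\|_{C^r_x}\le\nu^{-r}$. While $\|z\|_{H^5}\le\nu$, Lemma \ref{comm} gives
\[
\frac12\frac d{dt}\|z\|_{H^5}^2+\frac\nu2\|z\|_{H^6}^2\le C\nu^{-r}\|z\|_{H^5}^2+\nu^M .
\]
By interpolation, the first term on the right is at most $\frac\nu2\|z\|_{H^6}^2+C\nu^{-C_0}\|z\|_{H^{s_0}}^2$, where $C_0$ does not depend on $M$ or $n$. Thus
\[
\frac d{dt}\|z\|_{H^5}^2\le C(\nu^{2M-C_0}+\nu^M).
\]
Fixing $M$ large, we obtain by continuity that $\|z\|_{H^5}\le\nu^2$ on $[0,2\delta]$. Together with \eqref{enfinal}, this proves \eqref{response}.

\subsection*{Gluing}
On $[2\delta,h]$, let $w_1$ solve \eqref{free} with $w_1(2\delta)=v(2\delta)-g(2\delta)$, and now write $z=w_1-\bar w$. Then
\[
\pa_tz+B(g+\bar w,z)+Q(z)-\nu\Delta z=0,
\]
and $\|z(2\delta)\|_{H^5}\prec\nu\delta$ by \eqref{wbar} and \eqref{response}. Lemma \ref{stab}, the equation and \eqref{product} give
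\[
\|z\|_{H^5}+\|\pa_tz\|_{H^3}\prec\nu\delta\qquad\text{on }[2\delta,h].
\]
Let $\chi(t)\in[0,1]$ be a smooth cutoff, equal to $1$ near $2\delta$ and to $0$ near $h$, with $|\chi^{(i)}|\le C_ih^{-i}$. Put $w=\bar w+\chi z$. By \eqref{free} and \eqref{wbar},
\begin{equation}\label{wsmall}
\|w\|_{H^3}\prec\nu h,\qquad \|\pa_tw\|_{H^3}\prec\nu .
\end{equation}

We look for $m=g+y$ such that $m+w$ is a viscous solution with force $\cE(m)$. This condition is
\[
\pa_tw+B(m,w)+Q(w)-\nu\Delta w=\nu\Delta m .
\]
With $w$ given, it is a linear equation for $y$ that contains no time derivative of $y$. Using the equations for $\bar w$ and $z$, it reduces to
\begin{equation}\label{elliptic}
\Delta y-\nu^{-1}B(y,w)=\Gamma,\qquad \Gamma:=\nu^{-1}\big(\chi'z-\chi(1-\chi)Q(z)\big).
\end{equation}
The function $\Gamma$ has zero mean, vanishes near $t=2\delta$ and $t=h$, and satisfies
\[
\|\Gamma\|_{H^2}\prec\delta/h,\qquad \|\pa_t\Gamma\|_{H^2}\prec\delta/h^2 .
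\]
By \eqref{product} and \eqref{wsmall}, the operator $y\mapsto\nu^{-1}B(y,w)$ has norm $O_\prec(h)$ from $H^4$ to $H^2$. So for large $q$ and each $t$, equation \eqref{elliptic} has a unique solution of zero mean in $H^4$, and $\|y\|_{H^4}\prec\delta/h$. This solution vanishes near both endpoints. It is smooth in $(x,t)$, by elliptic regularity and the smoothness of $w$ and $\Gamma$. Differentiating \eqref{elliptic} in time gives
\[
\Delta\pa_ty-\nu^{-1}B(\pa_ty,w)=\pa_t\Gamma+\nu^{-1}B(y,\pa_tw),
\]
so that $\|\pa_ty\|_{H^4}\prec\delta/h^2$ by \eqref{wsmall}. Consequently,
\[
\|\cE(g+y)-\cE(g)\|_{C^1}\le C\|\pa_ty+B(g,y)+Q(y)\|_{H^3}\prec\delta/h^2 .
\]
Its integral over $[2\delta,h]$ is $O_\prec(\delta/h)=O_\prec(\nu^{2\kappa})$, which completes the proof of \eqref{stepcost}.

The function $m$, equal to $g+W$ on $[0,2\delta]$ and to $g+y$ on $[2\delta,h]$, is smooth and coincides with $g$ near $t=0$, $2\delta$ and $h$. At $t=2\delta$ we have $m+w=g+w_1=v$. By uniqueness, the viscous solution with force $\cE(m)$ and initial value $g(0)+w_0$ equals $m+w$ on $[2\delta,h]$. Its value at $t=h$ is therefore $g(h)+\bar w(h)$, as required. \qed

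\end{document}
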